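\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\f}{\mathfrak{f}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\tb}{\bar{\mathfrak{t}}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A single equation for elliptic associators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elliptic associators are defined by the pentagon and hexagon equations together with three equations in genus one. We prove that each of the three, taken alone, implies the rest of the system. This is the genus one counterpart of Furusho's theorem on the pentagon. In particular, one equation contains all the associator relations between the elliptic multiple zeta values $I_{\underline d}(\tau)$, and all the motivic relations between multiple zeta values.
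\end{abstract}

\maketitle

\section*{Introduction}

An associator is a group-like series $\Phi$ subject to a pentagon and two hexagon equations (\cite{Dr}). Applied to the KZ associator, these equations give relations between multiple zeta values. Furusho showed that the pentagon implies the hexagons (\cite{Fu}), and similar questions were studied for cyclotomic associators in \cite{EF}. The recent proof of the Deligne--Drinfeld conjecture (\cite{OA}; see also \cite{Wi,Hi}), together with \cite{Br}, shows that this one equation accounts for all motivic relations.

The corresponding objects in genus one are Enriquez's elliptic associators (\cite{En1}). They are quadruples $(\mu,\Phi,A,B)$, where $(\mu,\Phi)$ is an associator and $A,B$ are group-like series in two variables. There is one equation on $(\Phi,A)$, one on $(\Phi,B)$, and a commutator equation linking $A$ and $B$. The monodromy of the KZB connection of \cite{CEE} provides a solution $(A(\tau),B(\tau))$. Up to normalization, its coefficients are the elliptic multiple zeta values $I_{\underline d}(\tau)$, $J_{\underline d}(\tau)$ of \cite{En2}.

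We prove that \emph{each of the three genus one equations implies the whole system, including the pentagon and the hexagons} (Theorem \ref{thm:main}). For example, let $\Phi(a,b)=1+\frac{\mu^2}{24}[a,b]+\cdots$ be group-like, with $\mu$ invertible, and let $A$ be any series with constant term $1$. Suppose that
$$
\alpha^{3,1,2}\alpha^{2,3,1}\alpha^{1,2,3}=1,\qquad\text{where }\ \alpha=e^{\mu(t_{12}+t_{13})/2}A^{1,23}\Phi(t_{12},t_{23}).
$$
Then $(\mu,\Phi)$ is an associator, $A$ is group-like, and there is a series $B$, unique up to $B\mapsto BA^c$, for which $(\mu,\Phi,A,B)$ is an elliptic associator.

Section 1 fixes notation and lists the results that we use.

In Section 2, we realize the elliptic braid Lie algebras by Hamiltonians. This is a universal, classical form of the realization by differential operators in \cite{CEE}. The Poisson bracket combines those of \cite{Dr} and \cite{Ko}, and is the graded Goldman bracket of \cite{AKKN}.

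Section 3 treats the linearized equations. In the Hamiltonian realization, the linearized equation on $A$ says that a certain Hamiltonian is linear in one of its variables. This allows us to construct the missing half of a solution.

In Section 4, we pass to the nonlinear equations by successive approximation, as in \cite{Dr,Fu}. Section 5 gives the consequences for multiple zeta values and for the Lie algebra $\mathfrak r_{ell}$ of \cite{En1}.

We do not settle the main open problem of the subject, which is whether the associator equations give \emph{all} relations between elliptic multiple zeta values. Its geometric part is the generation conjecture \cite[Conjecture 10.1]{En1}, recently proved in length three (\cite{CLZ}). Our results hold in all lengths, and they reduce this conjecture to the determination of the kernel of one three-term operator. They do not determine that kernel.

\section{Preliminaries: associators and elliptic associators}

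In this section, we recall the definitions of \cite{Dr} and \cite{En1}. Lie algebras are defined over $\QQ$. Series have coefficients in a commutative $\QQ$-algebra $\kk$, and $\mu\in\kk^\times$.

\subsection{Lie algebras}

The Lie algebra $\t_n$ has generators $t_{ij}=t_{ji}$ ($1\le i\ne j\le n$) of weight $1$, and relations $[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. The element $t_{12}+t_{13}+t_{23}$ is central in $\t_3$. In weights $\geq2$, $\t_3$ coincides with the free Lie algebra on any two of its generators. We identify a series $\varphi(a,b)$ with $\varphi(t_{12},t_{23})$.

The Lie algebra $\tb_{1,n}$ has generators $x_i,y_i$ ($1\le i\le n$) of degree $1$, and relations
$$
\sum_i x_i=\sum_i y_i=0,\quad [x_i,x_j]=[y_i,y_j]=0,\quad [x_i,y_j]=[x_j,y_i]=:t_{ij},\quad [x_k,t_{ij}]=[y_k,t_{ij}]=0
$$
for distinct $i,j,k$. There is a morphism $\t_n\to\tb_{1,n}$, $t_{ij}\mapsto t_{ij}$, which sends weight $w$ to degree $2w$. The Lie algebra $\tb_{1,2}$ is the free Lie algebra $\f_2$ on $x=x_1$ and $y=y_1$. We put $t:=-[x,y]$.

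For $I\subset\{1,\ldots,n\}$, let $x_I=\sum_{i\in I}x_i$ and $y_I=\sum_{i\in I}y_i$. For a series $f(x,y)$, we write
$$
f_I:=f(x_I,y_I).
$$
This notation is never applied to the letter $t$. A partition of $\{1,\ldots,m\}$ into subsets $I_1,\ldots,I_n$ gives a morphism $\tb_{1,n}\to\tb_{1,m}$, $z\mapsto z^{I_1,\ldots,I_n}$, with $x_i\mapsto x_{I_i}$ and $y_i\mapsto y_{I_i}$. It also gives a compatible morphism $\t_n\to\t_m$. \emph{Deleting the $i$th strand} is the morphism $\tb_{1,3}\to\tb_{1,2}$ that kills $x_i$ and $y_i$ and renumbers the other generators.

\subsection{Associators}\label{sec:assoc}

We use the following facts from \cite[\S5]{Dr}. For every $\mu$, there is an associator $(\mu,\Phi)$. Every associator satisfies
\begin{equation}\label{eq:norm}
\log\Phi=\tfrac{\mu^2}{24}[a,b]+(\text{weight}\ge3).
\end{equation}
The graded Lie algebra $\grt$ lies in weights $\ge3$. Its elements $\sigma$ satisfy
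\begin{gather}
\sigma^{12,3,4}+\sigma^{1,2,34}=\sigma^{1,2,3}+\sigma^{1,23,4}+\sigma^{2,3,4},\label{eq:pent}\\
\sigma^{3,2,1}=-\sigma^{1,2,3},\quad \sigma^{1,2,3}+\sigma^{2,3,1}+\sigma^{3,1,2}=0,\quad [t_{12},\sigma^{1,2,3}]+[t_{13},\sigma^{1,3,2}]=0.\label{eq:hex}
\end{gather}
If $(\mu,\Phi)$ is an associator and $\sigma\in\grt\otimes\kk$ has weight $w$, then there is an associator $(\mu,\Phi+\sigma+(\text{weight}>w))$.

We also use Furusho's theorem (\cite{Fu}): a homogeneous Lie polynomial of weight $\ge3$ that satisfies \eqref{eq:pent} belongs to $\grt$.

\subsection{Elliptic associators}\label{sec:ell}

Write $(u,v)=uvu^{-1}v^{-1}$, and set
$$
\alpha_+=e^{\mu(t_{12}+t_{13})/2}A_1\Phi,\qquad \alpha_-=e^{-\mu(t_{12}+t_{13})/2}B_1\Phi .
$$
An elliptic associator consists of an associator $(\mu,\Phi)$ and of group-like series $A(x,y)$, $B(x,y)$ that satisfy the following identities in the completed enveloping algebra of $\tb_{1,3}$ (\cite[(25), (26)]{En1}):
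\begin{gather}
\alpha_+^{3,1,2}\alpha_+^{2,3,1}\alpha_+=1,\tag{A}\label{eq:A}\\
\alpha_-^{3,1,2}\alpha_-^{2,3,1}\alpha_-=1,\tag{B}\label{eq:B}\\
\big(\Phi^{-1}B_1\Phi,\ e^{-\mu t_{12}/2}(\Phi^{2,1,3})^{-1}A_2^{-1}\Phi^{2,1,3}e^{-\mu t_{12}/2}\big)=e^{\mu t_{12}}.\tag{C}\label{eq:C}
\end{gather}
Deleting the third strand in \eqref{eq:A} and \eqref{eq:C} gives
\begin{equation}\label{eq:comm}
(A,B)=e^{-\mu t}.
\end{equation}
The only result that we need from \cite[\S4]{En1} is that every associator over $\kk$ extends to an elliptic associator over $\kk$.

The group $\mathrm{SL}_2(\kk)$ acts on all the pairs $(x_i,y_i)$ simultaneously and fixes the $t_{ij}$. It therefore preserves each of \eqref{eq:A}, \eqref{eq:B}, \eqref{eq:C}.

\section{A Hamiltonian realization of $\tb_{1,n}$}

In this section, we map $\tb_{1,n}$ to a Lie algebra of cyclic words (Sections \ref{sec:ham} and \ref{sec:real}) and prove two injectivity statements (Section \ref{sec:inj}). Here and in Section 3 we work over $\QQ$. The statements are linear, so they remain true after tensoring with $\kk$.

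\subsection{Hamiltonians}\label{sec:ham}

Let $Z$ be a finite set of letters. For $u,v\in\Lie(Z)$, let $\la u,v\ra$ be the class of $uv$ in the space of cyclic words in $Z$. Let $\cH(Z)$ be the span of these classes. The pairing $\la\ ,\ \ra$ is symmetric and invariant. Derivations of $\Lie(Z)$ act on $\cH(Z)$, and inner derivations act by zero.

For $F\in\cH(Z)$ and $z\in Z$, there is a unique $\partial_zF\in\Lie(Z)$ such that the derivative of $F$ with respect to $z$, in the direction of a new letter $u$, is $\la u,\partial_zF\ra$. We use the following result (\cite[\S6]{Dr}, \cite{Ko}):
\begin{equation}\label{eq:poinc}
F\mapsto(\partial_zF)_{z\in Z}\ \text{ is a bijection from }\cH(Z)\text{ onto }\Big\{(u_z)_{z\in Z}\ \Big|\ \sum_z[z,u_z]=0\Big\}.
\end{equation}

For $Z=\{x,y,s_1,\ldots,s_m\}$, put
$$
\{F,G\}=\la\partial_xF,\partial_yG\ra-\la\partial_yF,\partial_xG\ra+\sum_i\la s_i,[\partial_{s_i}F,\partial_{s_i}G]\ra .
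$$
This is a Lie bracket. Indeed, cyclic words are separated by their values as traces on matrices of all sizes $N$, and the formula is then the Poisson bracket of $T^*\mathfrak{gl}_N\times(\mathfrak{gl}_N^*)^m$. The operator $\{F,-\}$ is induced by the derivation
$$
\xi_F:\quad x\mapsto-\partial_yF,\qquad y\mapsto\partial_xF,\qquad s_i\mapsto[s_i,\partial_{s_i}F].
$$
The map $F\mapsto\xi_F$ is a Lie algebra morphism, as one sees by adjoining a letter.

There is a Lie algebra morphism
$$
h:\t_m\to\cH(s_1,\ldots,s_m),\qquad t_{ij}\mapsto\la s_i,s_j\ra,
$$
and it is injective (\cite[\S6]{Dr}, \cite[\S3]{AT}). Let $\epsilon_i$ be the endomorphism of $\t_m$ that kills the generators with an index $i$ and fixes the others. Then $h(\epsilon_i\Pi)=h(\Pi)|_{s_i=0}$.

\subsection{The realization}\label{sec:real}

We work with the letters $x,y,s_1,\ldots,s_{n-1}$ and set
$$
s_n:=t-s_1-\cdots-s_{n-1}.
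$$
By Lazard elimination of $x$, the elements $x,t,s_1,\ldots,s_{n-1}$ generate a free Lie subalgebra, and generate it freely. Hence so do $s_1,\ldots,s_n$.

For $i<n$, put $X_i=\la x,s_i\ra$ and $Y_i=\la y,s_i\ra$. Put $X_n=-\sum_{i<n}X_i$ and $Y_n=-\sum_{i<n}Y_i$. For $i<n$ we have
\begin{equation}\label{eq:xi}
\xi_{X_i}:\ y\mapsto s_i,\ \ s_i\mapsto[s_i,x];\qquad\quad \xi_{Y_i}:\ x\mapsto-s_i,\ \ s_i\mapsto[s_i,y],
\end{equation}
the other letters being sent to zero. Both derivations kill $s_n$.

\begin{lemma}\label{lem:rho}
There is a Lie algebra morphism $\rho:\tb_{1,n}\to\cH(x,y,s_1,\ldots,s_{n-1})$ with $x_i\mapsto X_i$, $y_i\mapsto Y_i$ and $t_{ij}\mapsto\la s_i,s_j\ra$. For $\Pi\in\t_n$ and $i<n$,
\begin{equation}\label{eq:loc}
\rho([\Pi,x_i])=\la x,[s_i,\partial_{s_i}h(\Pi)]\ra,
\end{equation}
where the derivative is taken with $s_1,\ldots,s_n$ as independent letters.
\end{lemma}

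\begin{proof}
For $i,j<n$, we have $\{X_i,X_j\}=\{Y_i,Y_j\}=0$ and $\{X_i,Y_j\}=\la s_i,s_j\ra-\delta_{ij}\la s_i,t\ra$. It follows that $\{X_i,Y_j\}=\la s_i,s_j\ra$ for all distinct $i,j\le n$. Let $i,j,k$ be distinct. If $k<n$, then $\xi_{X_k}$ and $\xi_{Y_k}$ kill $s_i$ and $s_j$. If $k=n$, they act on $s_i$ and $s_j$ as $\ad x$ and $\ad y$. In both cases they kill $\la s_i,s_j\ra$. So $\rho$ is well defined.

For distinct $i,j\le n$, let $\theta_{ij}$ be the derivation with $s_i\mapsto[s_i,s_j]$ and $s_j\mapsto[s_j,s_i]$ that kills $x$, $y$ and the other $s_l$ ($l\le n$). One computes that $\xi_{\la s_i,s_j\ra}=\theta_{ij}$ if $i,j<n$, and that $\xi_{\la s_i,s_n\ra}=\theta_{in}+\ad s_i$. So $\{\rho(t_{ij}),-\}$ is induced by $\theta_{ij}$ in all cases. Hence $\{\rho(\Pi),-\}$ is induced by a derivation that kills $x$ and restricts to $\xi_{h(\Pi)}$ on $\Lie(s_1,\ldots,s_n)$. This gives \eqref{eq:loc}.
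\end{proof}

For $n=2$, we write $s=s_1$, $X=X_1$, $Y=Y_1$, and $P_f(s):=\rho(f)$ for $f\in\f_2$. For $I\subset\{1,\ldots,n-1\}$, the substitution $s\mapsto\sum_{i\in I}s_i$ preserves brackets. Therefore
\begin{equation}\label{eq:cable}
\rho(f_I)=P_f\Big(\sum_{i\in I}s_i\Big).
\end{equation}

\begin{lemma}\label{lem:faith}
\textup{(a)} For $f\in\f_2$, we have $P_f(s)=\la s,f\ra+O(s^2)$. For $n=3$ and a Lie polynomial $\gamma$,
$$
\rho(\gamma(x_2,y_2,t_{12}))=\la s_2,\gamma(x,y,s_1)\ra+O(s_2^2),
$$
and likewise with $1$ and $2$ exchanged. Here $O(s^2)$ denotes terms of degree $\ge2$ in $s$.

\textup{(b)} For $n=3$, $\rho$ is injective. The kernel of the deletion of the $i$th strand is freely generated by $x_i,y_i,t_{ij}$, for either $j\neq i$. The map $\t_3\to\tb_{1,3}$ is injective in weights $\ge2$.
\end{lemma}

\begin{proof}
If $F=\la s_2,u\ra+O(s_2^2)$ and $G=\la s_2,v\ra+O(s_2^2)$, with $u,v$ independent of $s_2$, then $\{F,G\}=\la s_2,[u,v]\ra+O(s_2^2)$. This gives (a).

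The subalgebra of $\tb_{1,3}$ generated by $x_2,y_2,t_{12}$ is an ideal, because $[x_1+x_2,t_{12}]=[y_1+y_2,t_{12}]=0$. So every element has the form $f_1+\gamma(x_2,y_2,t_{12})$, and deleting the second strand sends it to $f$. If $\rho$ kills this element, then setting $s_2=0$ gives $f=0$, and (a) then gives $\gamma=0$. By symmetry of the strands, this proves the first two statements of (b).

An element of $\t_3$ of weight $\ge2$ can be written $\gamma(t_{12}+t_{23},t_{12})$, and $t_{12}+t_{23}=-[x_2,y_2]$ in $\tb_{1,3}$. So its image under $\rho$ is
\begin{equation}\label{eq:t3}
\la s_2,\gamma(t,s_1)\ra+O(s_2^2),
\end{equation}
which vanishes only if $\gamma=0$.
\end{proof}

\subsection{Two injectivity statements}\label{sec:inj}

\begin{lemma}\label{lem:pair}
Let $\lambda$ be a Lie polynomial without linear term. If $\la x,\lambda(t,s_1,\ldots,s_m)\ra=0$ in $\cH(x,y,s_1,\ldots,s_m)$, then $\lambda=0$. The same holds with $\la y,-\ra$ in place of $\la x,-\ra$.
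\end{lemma}

\begin{proof}
Let $F=\la x,\lambda(u,s_1,\ldots,s_m)\ra$, where $u$ is a new letter. The substitution $u\mapsto t$ is injective on $\Lie(x,u,s_1,\ldots,s_m)$ and commutes with the $\partial_{s_i}$. So $\partial_{s_i}F=0$ for all $i$. Then $F$ does not involve the $s_i$, and neither does $\lambda=\partial_xF$. Hence $\lambda=0$. The second statement follows by exchanging $x$ and $y$.
\end{proof}

\begin{lemma}\label{lem:rot}
Consider the derivation $s\mapsto[s,x]$, $x\mapsto0$, $u\mapsto0$. It is injective on the span of the cyclic words in $x,s,u$ that contain both $s$ and $u$.
\end{lemma}

\begin{proof}
Fix the number $r$ of letters other than $x$. For $z_1,\ldots,z_r\in\{s,u\}$, encode the cyclic word $z_1x^{m_1}\cdots z_rx^{m_r}$ by the monomial $v_1^{m_1}\cdots v_r^{m_r}$. The span in question is then the space of $\mathbb Z/r$-coinvariants of $\bigoplus\QQ[v_1,\ldots,v_r]$, where the sum runs over the non-constant sequences $(z_1,\ldots,z_r)$. On each summand, the derivation is multiplication by
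$$
\sum_{i:\,z_i=s}(v_i-v_{i-1})\qquad(v_0=v_r).
$$
This linear form is not zero, so the multiplication is injective. It commutes with $\mathbb Z/r$, and taking coinvariants is exact over $\QQ$.
\end{proof}

\section{The linearized equations}

In this section, we treat the linearization of \eqref{eq:A}, first with $\Phi$ fixed (Section \ref{sec:add}) and then with $\Phi$ variable (Section \ref{sec:pent}). The linearization of \eqref{eq:C} is reduced to these cases in Section \ref{sec:lincomm}.

\subsection{Additive elements and derivations}\label{sec:add}

We call $f\in\f_2$ \emph{additive} if $f_{12}=f_1+f_2$ in $\tb_{1,3}$. If $f$ has odd degree, then $f_3=-f_{12}$, so this means that $f_1+f_2+f_3=0$. By \eqref{eq:cable} and Lemma \ref{lem:faith}, $f$ is additive if and only if $P_f(s_1+s_2)=P_f(s_1)+P_f(s_2)$. Putting $s_1=s_2$, we obtain
\begin{equation}\label{eq:lin}
f\text{ is additive}\iff P_f(s)=\la s,f\ra .
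\end{equation}

\begin{proposition}\label{prop:half}
Let $D$ be a homogeneous derivation of $\f_2$ of even degree with $D(t)=0$. Put $f=D(x)$ and $g=D(y)$. If $f$ is additive, then so is $g$, and there is a derivation of $\tb_{1,3}$ with
$$
x_i\mapsto f_i,\qquad y_i\mapsto g_i,\qquad t_{ij}\mapsto0 .
$$
\end{proposition}

\begin{proof}
We have $[f,y]+[x,g]=0$. By \eqref{eq:poinc}, $D=\xi_H$ for some $H\in\cH(x,y)$. Put $\zeta=P_g(s)-\la s,g\ra$, which is $O(s^2)$. We must show that $\zeta=0$.

\emph{Step 1: $\{X,\zeta\}=0$.} We have $\{H,X\}=\la s,f\ra=P_f$ and $\{H,Y\}=\la s,g\ra$. Moreover, $H$ commutes with $\{X,Y\}=\la s,s-t\ra$. The Jacobi identity gives
$$
\{P_f,Y\}+\{X,\la s,g\ra\}=0 .
$$
Applying $\rho$ to $[f,y]+[x,g]=0$ gives $\{P_f,Y\}+\{X,P_g\}=0$. The claim follows by subtraction.

\emph{Step 2: $\zeta$ does not involve $y$.} By \eqref{eq:xi}, $\xi_X=\xi'+\xi''$, where $\xi':s\mapsto[s,x]$ preserves the degree in $s$ and $\xi'':y\mapsto s$ raises it. On $\Lie(x,s)$, $\xi_X$ is inner. So $\xi_X$ kills the part of $\zeta$ that does not involve $y$, and hence also the remaining part $\zeta_0$. The component of $\zeta_0$ of lowest degree in $s$ is killed by $\xi'$, and all its words contain both $s$ and $y$. Lemma \ref{lem:rot} gives $\zeta_0=0$.

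\emph{Step 3: $\zeta=0$.} The element $\omega=g_1+g_2+g_3$ is invariant under permutations of the strands. Since $g$ has odd degree,
$$
\rho(\omega)=\zeta(s_1)+\zeta(s_2)-\zeta(s_1+s_2).
$$
By Step 2, this lies in $\cH(x,s_1,s_2)$, and $\xi_{X_3}$ is inner on $\Lie(x,s_1,s_2)$. As $\rho$ is injective, $[x_3,\omega]=0$. By symmetry, $[x_1,\omega]=0$. So $\rho(\omega)$ is killed by $s_1\mapsto[s_1,x]$. All its words contain both $s_1$ and $s_2$, and Lemma \ref{lem:rot} gives $\rho(\omega)=0$. Thus $g$ is additive.

By \eqref{eq:cable} and \eqref{eq:lin}, $\{H,-\}$ sends $X_i$ to $\rho(f_i)$ and $Y_i$ to $\rho(g_i)$ for $i=1,2$, and therefore also for $i=3$. It kills the $\la s_i,s_j\ra$ because $D(t)=0$. Its restriction to the image of $\rho$ is the required derivation.
\end{proof}

\begin{corollary}\label{cor:act}
Let $D$ be as in Proposition \ref{prop:half}, of positive degree and with $D(x)$ additive. If $(\mu,\Phi,A,B)$ is an elliptic associator, then so is $(\mu,\Phi,e^D(A),e^D(B))$.
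\end{corollary}

\begin{proof}
Apply the exponential of the derivation of $\tb_{1,3}$ to \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C}.
\end{proof}

We now determine which additive elements have the form $D(x)$.

\begin{proposition}\label{prop:exist}
Let $f$ be additive of odd degree $N\ge3$, and put $\beta=[x_1,f_2]+[f_1,x_2]$. Assume that $\beta$ lies in the image of $\t_3$, and that $\beta=0$ if $N=3$. Then $f=D(x)$ for a derivation $D$ of degree $N-1$ with $D(t)=0$.
\end{proposition}

\begin{proof}
Let $f'(u)$ be the derivative of $f$ with respect to $y$ in the direction $u$. By \eqref{eq:xi} and \eqref{eq:lin},
\begin{equation}\label{eq:beta}
\rho(\beta)=\la s_2,f'(s_1)\ra-\la s_1,f'(s_2)\ra .
\end{equation}

We first show that $\beta=0$ when $N\ge5$. Write $\beta=\gamma(t_{12}+t_{23},t_{12})$, of weight $w=(N+1)/2\ge3$. Since \eqref{eq:beta} has degree one in $s_1$, \eqref{eq:t3} shows that $\gamma$ has degree one in its second argument. Modulo the center, $t_{12}+t_{23}=-t_{13}$, so $\beta=c\,(\ad t_{13})^{w-1}(t_{12})$ for a scalar $c$. Exchanging $1$ and $2$ gives
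$$
\beta=c\,(\ad t_{13})^{w-1}(t_{12})=c'\,(\ad(t_{13}+t_{12}))^{w-1}(t_{12}).
$$
Compare the components of degree $w-1\ge2$ in $t_{12}$, in the free Lie algebra on $t_{12},t_{13}$. We get $c'(\ad t_{12})^{w-2}[t_{13},t_{12}]=0$. So $c'=0$ and $\beta=0$.

Thus $\la s_2,f'(s_1)\ra=\la s_1,f'(s_2)\ra$. This identity holds for each component $f^{(d)}$ of degree $d$ in $y$. Put $H=-\sum_d\la y,f^{(d)}\ra/(d+1)$. The derivative of $\la y,f^{(d)}\ra$ with respect to $y$ in the direction $u$ is
$$
\la u,f^{(d)}\ra+\la y,(f^{(d)})'(u)\ra=\la u,f^{(d)}\ra+\la u,(f^{(d)})'(y)\ra=(d+1)\la u,f^{(d)}\ra .
$$
So $\partial_yH=-f$, and $D=\xi_H$ has the required properties.
\end{proof}

\begin{remark}
The assumption for $N=3$ is necessary. The element $f=[y,t]$ is additive, and $\rho(\beta)=3\la s_2,[s_1,t]\ra\ne0$. It corresponds to a change of $\mu^2$.
\end{remark}

\subsection{The pentagon}\label{sec:pent}

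\begin{proposition}\label{prop:pent}
Let $f\in\f_2$, and let $\phi,\phi'\in\t_3$ have weight $w\ge2$. If
\begin{equation}\label{eq:twisted}
f_{12}=f_1+f_2+[x_1,\phi]+[x_2,\phi']
\end{equation}
in $\tb_{1,3}$, then $\phi$ satisfies \eqref{eq:pent}. In particular, $\phi\in\grt$ if $w\ge3$.
\end{proposition}

\begin{proof}
In $\tb_{1,4}$, add the images of \eqref{eq:twisted} under the partitions $(12,3,4)$ and $(1,2,34)$, and subtract its images under $(1,23,4)$ and $(2,3,14)$. All the terms $f_I$ cancel. What remains is $\sum_{i=1}^3[x_i,\Pi_i]=0$, with $\Pi_i\in\t_4$ and
$$
\Pi_1=\phi^{12,3,4}+\phi^{1,2,34}-\phi^{1,23,4}.
$$
By \eqref{eq:loc} and Lemma \ref{lem:pair},
$$
\sum_{i=1}^3[s_i,\partial_{s_i}h(\Pi_i)]=0
$$
in the free Lie algebra on $s_1,\ldots,s_4$. By \eqref{eq:poinc}, there is $F\in\cH(s_1,\ldots,s_4)$ with $\partial_{s_4}F=0$ and $\partial_{s_1}F=\partial_{s_1}h(\Pi_1)$. So $h(\Pi_1)$ is the sum of an element without $s_4$ and an element without $s_1$. Since $h$ is injective,
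$$
(1-\epsilon_1)(1-\epsilon_4)\Pi_1=0 .
$$
As $w\ge2$, we have $\epsilon_4\Pi_1=\phi^{1,2,3}$, $\epsilon_1\Pi_1=\phi^{2,3,4}$ and $\epsilon_1\epsilon_4\Pi_1=0$. This is \eqref{eq:pent}. The last statement is Furusho's theorem.
\end{proof}

\subsection{The commutator equation}\label{sec:lincomm}

\begin{proposition}\label{prop:comm}
Let $f,g\in\f_2$ have degree $N\ge2$. Let $\varphi\in\t_3$ be zero, or of weight $(N-1)/2\ge2$. Assume that
\begin{equation}\label{eq:linC}
\big[g_1+[y_1,\varphi^{1,2,3}],\,x_2\big]+\big[y_1,\,f_2+[x_2,\varphi^{2,1,3}]\big]=0 .
\end{equation}
If $N$ is even, then $f=g=0$. If $N$ is odd, then $[f,y]+[x,g]=0$ and $\varphi\in\grt$, and $f$ is additive when $\varphi=0$.
\end{proposition}

\begin{proof}
Deleting the third strand gives
\begin{equation}\label{eq:del}
[x,g]+(-1)^N[y,f]=0 .
\end{equation}

Let $N$ be even, so that $\varphi=0$. By \eqref{eq:poinc}, $g=\partial_xH$ and $f=\partial_yH$ with $H$ of degree $N+1$. Apply $\rho$ to \eqref{eq:linC} and take the part of degree one in each of $s_1,s_2$. We obtain
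$$
\la s_2,\partial_y\la s_1,g\ra\ra+\la s_1,\partial_x\la s_2,f\ra\ra=0 .
$$
Both terms equal the mixed second derivative of $H$ with respect to $x$ and $y$, in the directions $s_1$ and $s_2$. So this derivative vanishes. Setting $s_1=x$ and $s_2=y$, we see that no word of $H$ contains both $x$ and $y$. As $H$ has degree $\ge3$, it is zero.

Let $N$ be odd. Put $\psi=\varphi^{2,1,3}-\varphi^{1,2,3}$. By the Jacobi identity, \eqref{eq:linC} reads
$$
[g_1,x_2]+\big[y_1,f_2+[x_2,\psi]\big]=[t_{12},\varphi^{1,2,3}].
$$
Add to this its image under the exchange of $2$ and $3$, and use \eqref{eq:del}. We get $[y_1,\omega]=K$, where
$$
\omega=f_1+f_2+f_3+[x_2,\psi^{1,2,3}]+[x_3,\psi^{1,3,2}],\qquad K=[t_{12},\varphi^{1,2,3}]+[t_{13},\varphi^{1,3,2}].
$$
Deleting the first strand kills $\omega$. So $\omega$ lies in the free Lie algebra on $x_1,y_1,t_{12}$, which we identify with $\Lie(x,y,s)$. Since $t_{12}+t_{13}=-[x_1,y_1]$, we have $K=\lambda(t,s)$ for some $\lambda$ without linear term. Now $\la y,K\ra=\la y,[y,\omega]\ra=0$, so $K=0$ by Lemma \ref{lem:pair}. Then $\omega$ commutes with a free generator and has degree $>1$, so $\omega=0$.

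If $\varphi=0$, this says that $f$ is additive. If $\varphi=c[t_{12},t_{23}]$, then $K=c[t_{13}-t_{12},[t_{12},t_{13}]]$, so $c=0$.

Suppose that $\varphi$ has weight $\ge3$. After a cyclic renumbering, $\omega=0$ is an equation of the form \eqref{eq:twisted} with $\phi=\varphi^{1,3,2}-\varphi^{3,1,2}$. By Proposition \ref{prop:pent}, $\phi\in\grt$. By \eqref{eq:hex}, $\phi^{1,3,2}-\phi^{3,1,2}=\phi$. Hence $\chi=\varphi-\phi$ is symmetric in its first two indices, and $E_{ij}:=[t_{ij},\chi^{i,j,k}]$ depends only on the pair $\{i,j\}$. The identity $K=0$ and the last identity of \eqref{eq:hex} give $E_{12}+E_{13}=0$. By symmetry, also $E_{12}+E_{23}=E_{13}+E_{23}=0$. So $E_{12}=0$, which gives $\chi=0$ and $\varphi\in\grt$.
\end{proof}

\section{Each equation implies the others}

In this section, we compare two solutions of one equation in the first degree where they differ (Sections \ref{sec:compA} and \ref{sec:compC}). We then deduce the main theorem (Section \ref{sec:main}). Throughout, $\Phi$ and $\Phi'$ are group-like series without linear term. They are not assumed to be associators.

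\subsection{Solutions of \eqref{eq:A} and \eqref{eq:B}}\label{sec:compA}

Put $U=e^{\mu t/2}A$ in the case of \eqref{eq:A}, and $U=e^{-\mu t/2}B$ in the case of \eqref{eq:B}. Both equations become
\begin{equation}\label{eq:U}
U_3\,\Phi^{3,1,2}\,U_2\,\Phi^{2,3,1}\,U_1\,\Phi^{1,2,3}=1 .
\end{equation}

\begin{lemma}\label{lem:odd}
Let $\Phi$ satisfy \eqref{eq:norm}, and let $U$ be a series with constant term $1$ that satisfies \eqref{eq:U}. Then $U=e^u$, where $u$ is a Lie series whose terms all have odd degree. An element of $\mathrm{SL}_2(\kk)$ takes the linear part of $u$ to $x$.
\end{lemma}

\begin{proof}
There is a morphism $\tb_{1,3}\to\f_2\oplus\f_2$ that sends $(x_1,y_1)$ and $(x_2,y_2)$ to the generators of the two summands. The images of the $t_{ij}$ commute, so the three factors $\Phi$ are sent to $1$. With $U^-=U(-x,-y)$, we get $\Delta(U^-)\,(U\otimes U)=1$. Applying the counit to one factor gives $U^-=U^{-1}$, and then $\Delta(U)=U\otimes U$. This proves the first statement.

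Let $px+qy$ be the linear part of $u$. Modulo the ideal $(p,q)$, the component of degree $4$ of \eqref{eq:U} is $\frac{\mu^2}{8}[t_{12},t_{23}]=0$. This bracket is not zero in $\tb_{1,3}$, by Lemma \ref{lem:faith}, and $\mu$ is invertible. So $(p,q)=\kk$.
\end{proof}

\begin{lemma}\label{lem:compA}
Let $(\Phi,e^u)$ and $(\Phi',e^{u'})$ satisfy \eqref{eq:norm} and \eqref{eq:U}, where $u$ and $u'$ have linear part $x$. Let $N\ge3$ be odd, and assume that
$$
u-u'=f+(\text{degree}>N),\qquad\log\Phi-\log\Phi'=\varphi+(\text{degree}>N-1),
$$
with $f$ of degree $N$ and $\varphi$ of degree $N-1$. Then $\varphi\in\grt\otimes\kk$. If $\varphi=0$, then $f$ is additive, and $f=D(x)$ for a derivation $D$ of degree $N-1$ with $D(t)=0$.
\end{lemma}

\begin{proof}
Put $v_3=u_3$, $v_2=\Ad(\Phi^{3,1,2})u_2$, $v_1=\Ad(\Phi^{3,1,2}\Phi^{2,3,1})u_1$ and $\Psi=\Phi^{3,1,2}\Phi^{2,3,1}\Phi^{1,2,3}$. Then \eqref{eq:U} reads
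\begin{equation}\label{eq:bch}
\log(e^{v_3}e^{v_2}e^{v_1})=-\log\Psi .
\end{equation}
The $v_i$ are odd, with linear parts $x_i$. The right side is even and comes from $\t_3$. With the same notation for the second solution, $v_i-v_i'=F_i+(\text{degree}\ge N+2)$, where
$$
F_3=f_3,\qquad F_2=f_2+[\varphi^{3,1,2},x_2],\qquad F_1=f_1+[\varphi^{3,1,2}+\varphi^{2,3,1},x_1].
$$

Subtract the two equations \eqref{eq:bch}. Degree $N-1$ gives $\varphi^{1,2,3}+\varphi^{2,3,1}+\varphi^{3,1,2}=0$. Degree $N$ gives $F_1+F_2+F_3=0$, that is,
$$
f_{12}=f_1+f_2+[x_1,\varphi^{1,2,3}]-[x_2,\varphi^{3,1,2}].
$$
By \eqref{eq:norm}, $\varphi$ is zero or has weight $\ge3$. So $\varphi\in\grt\otimes\kk$ by Proposition \ref{prop:pent}.

Suppose that $\varphi=0$. Then $f$ is additive. In degree $N+1$, only the quadratic terms of the Campbell--Hausdorff series contribute to the difference of the left sides. Since $\sum_i x_i=\sum_i f_i=0$, they give
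$$
\tfrac12\sum_{i>j}\big([f_i,x_j]+[x_i,f_j]\big)=-\tfrac12\big([x_1,f_2]+[f_1,x_2]\big).
$$
This element therefore comes from $\t_3$. For $N=3$ it is zero, by \eqref{eq:norm}. We conclude by Proposition \ref{prop:exist}.
\end{proof}

\subsection{Solutions of \eqref{eq:C}}\label{sec:compC}

Let $A$ and $B$ be group-like. In degree $2$, \eqref{eq:C} says that the linear parts of $A$ and $B$ have determinant $\mu$. So an element of $\mathrm{SL}_2(\kk)$ takes them to $x$ and $\mu y$.

\begin{lemma}\label{lem:compC}
Let $(\Phi,A,B)$ and $(\Phi',A',B')$ be group-like solutions of \eqref{eq:C}, with linear parts $x$ and $\mu y$. Let $N\ge2$, and assume that, up to terms of higher degree,
$$
\log A-\log A'=f,\qquad\log B-\log B'=\mu g,\qquad\log\Phi-\log\Phi'=\varphi,
$$
with $f,g$ of degree $N$ and $\varphi$ of degree $N-1$. Then $\varphi\in\grt\otimes\kk$. If $N$ is even, then $f=g=0$. If $N$ is odd and $\varphi=0$, then $f$ is additive, and the derivation $D:x\mapsto f$, $y\mapsto g$ kills $t$.
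\end{lemma}

\begin{proof}
The logarithms of the two entries of the commutator in \eqref{eq:C} have linear parts $\mu y_1$ and $-x_2$. Between the two solutions they first differ in degree $N$, by $\mu(g_1+[y_1,\varphi^{1,2,3}])$ and by $-(f_2+[x_2,\varphi^{2,1,3}])$. So the difference of the two equations in degree $N+1$ is $-\mu$ times \eqref{eq:linC}. We conclude by Proposition \ref{prop:comm}.
\end{proof}

\subsection{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\kk$ be a commutative $\QQ$-algebra and $\mu\in\kk^\times$. Let $\Phi$ be a group-like series without linear term.
\begin{enumerate}
\item[(a)] Assume \eqref{eq:norm}, and let $A$ be a series with constant term $1$ that satisfies \eqref{eq:A}. Then there is $B$ such that $(\mu,\Phi,A,B)$ is an elliptic associator. The possible $B$ are exactly the group-like solutions of $(A,B)=e^{-\mu t}$, and they form one family $\{BA^c\}_{c\in\kk}$.
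\item[(b)] Assume \eqref{eq:norm}, and let $B$ be a series with constant term $1$ that satisfies \eqref{eq:B}. Then there is $A$ such that $(\mu,\Phi,A,B)$ is an elliptic associator. The possible $A$ are exactly the group-like solutions of $(A,B)=e^{-\mu t}$, and they form one family $\{AB^c\}_{c\in\kk}$.
\item[(c)] Let $A,B$ be group-like series that satisfy \eqref{eq:C}. Then $(\mu,\Phi,A,B)$ is an elliptic associator.
\end{enumerate}
In each case, $(\mu,\Phi)$ therefore satisfies the pentagon and hexagon equations.
\end{theorem}

\begin{proof}
By \emph{the given series} we mean $A$ in case (a), $B$ in case (b), and the pair $A,B$ in case (c). Using $\mathrm{SL}_2(\kk)$, we normalize their linear parts as in Lemma \ref{lem:odd} or Section \ref{sec:compC}.

\emph{Step 1.} Let $w\le\infty$, and let $(\mu,\Phi')$ be an associator that agrees with $\Phi$ in weights $<w$. We show that some elliptic associator $(\mu,\Phi',A',B')$ agrees with the given series in degrees $\le2w$.

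Start with any elliptic associator that extends $(\mu,\Phi')$ (Section \ref{sec:ell}), and normalize its linear parts in the same way. Suppose that it agrees with the given series in degrees $<N$, where $2\le N\le2w$. The series $\Phi$ and $\Phi'$ agree in degrees $\le N-1$. If $N$ is even, there is agreement in degree $N$ as well, by Lemma \ref{lem:odd} or Lemma \ref{lem:compC}. If $N$ is odd, then Lemma \ref{lem:compA} or Lemma \ref{lem:compC} applies with $\varphi=0$ and provides a derivation $D$. By Corollary \ref{cor:act}, $(\mu,\Phi',e^D(A'),e^D(B'))$ is an elliptic associator, and it agrees with the given series in degrees $\le N$. If $w=\infty$, the process converges, because $D$ has degree $N-1$.

\emph{Step 2.} We show that $(\mu,\Phi)$ is an associator. Every associator $(\mu,\Phi')$ agrees with $\Phi$ in weights $<2$. Suppose that $\Phi'$ agrees with $\Phi$ in weights $<w$, and let $\varphi$ be the difference in weight $w$. Choose $A',B'$ as in Step 1, and apply Lemma \ref{lem:compA} or Lemma \ref{lem:compC} with $N=2w+1$. We obtain $\varphi\in\grt\otimes\kk$. By Section \ref{sec:assoc}, some associator agrees with $\Phi$ in weights $\le w$. By induction, $\Phi$ is a limit of associators with parameter $\mu$, and so is one itself.

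\emph{Step 3.} Apply Step 1 with $\Phi'=\Phi$ and $w=\infty$. This proves (c), and the existence statements in (a) and (b).

It remains to describe the possible $B$ in (a); the case (b) is the same. Fix one of them. By \eqref{eq:comm}, every possible choice $\tilde B$ satisfies $(A,\tilde B)=e^{-\mu t}$. For a group-like $\tilde B$, this equation says that $B^{-1}\tilde B$ commutes with $A$. A continuous automorphism takes $\log A$ to $x$, whose centralizer among Lie series is $\kk x$. So the solutions are the series $BA^c$.

Conversely, let $c\in\kk$. The linear parts $\ell_A,\ell_B$ of $A,B$ form a basis of $\kk x\oplus\kk y$. Apply to $(A,B)$ the element of $\mathrm{SL}_2(\kk)$ that fixes $\ell_A$ and sends $\ell_B$ to $\ell_B+c\ell_A$. Use the result as the starting point of Step 1, which does not change linear parts. We obtain an elliptic associator $(\mu,\Phi,A,\tilde B)$ in which $\tilde B$ has linear part $\ell_B+c\ell_A$. Hence $\tilde B=BA^c$.
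\end{proof}

\section{Relations between elliptic multiple zeta values}

In this section, we restate Theorem \ref{thm:main} in terms of ideals of relations and of the Lie algebra $\mathfrak r_{ell}$.

\subsection{Ideals of relations}

Let $R$ be the polynomial ring over $\QQ[\mu^{\pm1}]$ in the coefficients of weight $\ge3$ of a generic Lie series $\log\Phi$ satisfying \eqref{eq:norm}. Let $S$ be the polynomial ring over $R$ in the coefficients of a generic series $A$ with constant term $1$. Let $\mathcal I\subset S$ be the ideal generated by the coefficients of equation \eqref{eq:A}.

\begin{corollary}
\textup{(a)} An element of $S$ vanishes on the scheme of elliptic associators if and only if it lies in $\mathcal I$.

\textup{(b)} $\mathcal I\cap R$ is the ideal of the scheme of associators.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main}(a) to the tautological solution of \eqref{eq:A} over $\kk=S/\mathcal I$. It extends to an elliptic associator over $\kk$. This proves (a), and shows that $\mathcal I$ contains the ideal of associators. Conversely, every associator extends to an elliptic associator, so $\mathcal I\cap R$ vanishes on the scheme of associators.
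\end{proof}

By (a), every relation between multiple zeta values and the $I_{\underline d}(\tau)$ that follows from the elliptic associator equations already follows from \eqref{eq:A}. This includes the shuffle relations between the $I_{\underline d}(\tau)$, and the relations obtained by eliminating the $J_{\underline d}(\tau)$.

By \cite{Br} and \cite{OA}, the ideal in (b) is the ideal of relations between motivic multiple zeta values and the motivic $2\pi\mathrm i$. So eliminating $A$ from \eqref{eq:A} yields exactly the motivic relations.

\subsection{The Lie algebra $\mathfrak r_{ell}$}

In \cite{En1}, the graded Lie algebra $\mathfrak r_{ell}$ is defined as the space of derivations $x\mapsto f$, $y\mapsto g$ of $\f_2$ that satisfy five equations in $\tb_{1,3}$:
$$
\sum_if_i=\sum_ig_i=[x_1,f_2]+[f_1,x_2]=[y_1,g_2]+[g_1,y_2]=[x_1,g_2]+[f_1,y_2]=0 .
$$

\begin{corollary}
A derivation $D$ of $\f_2$ belongs to $\mathfrak r_{ell}$ if and only if $D([x,y])=0$ and $f=D(x)$ satisfies
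\begin{equation}\label{eq:three}
f(x_1,y_1)+f(x_2,y_2)+f(x_3,y_3)=0 .
\end{equation}
\end{corollary}

\begin{proof}
If $D\in\mathfrak r_{ell}$, deleting the third strand shows that $f$ and $g$ are odd and that $[x,g]+[f,y]=0$.

For the converse, we may assume that $D$ is homogeneous. If its degree is odd, deleting a strand in \eqref{eq:three} gives $f=0$. Then $[x,g]=0$, so $D=0$. If its degree is even, Proposition \ref{prop:half} provides a derivation of $\tb_{1,3}$. Applying it to the defining relations gives the five equations.
\end{proof}

The generation conjecture is thus equivalent to the following statement: the derivations that kill $[x,y]$ and satisfy \eqref{eq:three} are generated by $\mathfrak{sl}_2$ and the derivations $\delta_{2n}$ of \cite{En1,En2}. This statement remains open.

\end{document}
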